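# Quenched invariance principles for degenerate dynamical conductances under low moment conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a random walk on $\mathbb Z^d$ among stationary ergodic time-dependent conductances, and let $T_e$ be the time an edge needs to accumulate unit conductance. For bounded conductances, Biskup and Rodriguez proved a quenched invariance principle when $T_e$ has more than $4d$ moments. We show that more than $2-\frac2{d+2}$ moments suffice, and that fewer than $2-\frac2d$ do not. We also prove the quenched invariance principle in every dimension when the conductances and their reciprocals are merely integrable. For $d\ge3$ this improves the known results even for static conductances.

## 1. Setting and results

Let $d\ge1$, and let $(\tau_{t,x})$ be a jointly measurable, measure-preserving, ergodic action of $\mathbb R\times\mathbb Z^d$ on $(\Omega,\mathcal F,\mathbb P)$. A random field is *stationary* if shifting its arguments by $(t,x)$ amounts to replacing $\omega$ by $\tau_{t,x}\omega$. Let $a_t(x,y)=a_t(y,x)\in[0,\infty)$ be a stationary field on the nearest-neighbour edges. Under $P_\omega$, the walk $X$ starts from $0$ at time $0$ and has generator
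$$L_tf(x)=\sum_{y\sim x}a_t(x,y)\,[f(y)-f(x)].$$
Put
$$T_e=\inf\Big\{t\ge0:\int_0^ta_s(e)\,ds\ge1\Big\}.$$
The *quenched invariance principle* (QIP) is the statement that, for $\mathbb P$-a.e. $\omega$, the process $t\mapsto n^{-1/2}X_{nt}$ converges in law under $P_\omega$ to a Brownian motion with deterministic, positive definite covariance.

### Best previous results

For conductances in $[0,1]$ that may vanish, the QIP is known if $\mathbb ET_e^\vartheta<\infty$ for some

- $\vartheta>4d$, when $d\ge2$ (Biskup–Rodriguez [BR, Theorem 1.2]);
- $\vartheta>3$, when $d=1$ (Biskup–Pan [BPa]).

For positive conductances with $\mathbb Ea^p<\infty$ and $\mathbb Ea^{-q}<\infty$, it is known

- for dynamical conductances, if $\frac1{p-1}+\frac1{(p-1)q}+\frac1q<\frac2d$ (Andres–Chiarini–Deuschel–Slowik [ACDS]), or if $d=1$ and $p=q=1$ (Biskup [B2]);
- for static conductances, if $d\le2$ and $p=q=1$ (Biskup [B1]), or if $d\ge3$ and $\frac1p+\frac1q<\frac2{d-1}$ (Bella–Schäffner [BS], improving [ADS]).

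The last condition is essentially optimal for everywhere sublinearity of the corrector. Whether it is needed for the QIP is left open in [BS].

### New results

**Theorem 1.** *The QIP holds under any one of the following assumptions, imposed on all edges $e$.*

(i) *$d\ge1$, $a_t(e)\in[0,1]$, and $\mathbb ET_e^\vartheta<\infty$ for some $\vartheta>\gamma:=2-\frac2{d+2}$.*

(ii) *$d\ge1$, $\mathbb E\,a_0(e)<\infty$ and $\mathbb E[a_0(e)^{-1}]<\infty$.*

(iii) *$d=1$, $a_t(e)\in[0,1]$, and $\mathbb ET_e<\infty$.*

**Theorem 2.** *Let $\vartheta_*(1)=1$, $\vartheta_*(2)=\frac65$, and $\vartheta_*(d)=2-\frac2d$ for $d\ge3$. There is a stationary ergodic environment with $a_t(e)\in[0,1]$ and $\mathbb ET_e^\vartheta<\infty$ for all $0<\vartheta<\vartheta_*(d)$, in which $t^{-1/2}X_t\cdot e_d\to0$ in annealed probability. In particular the QIP fails.*

Problem 1.3 of [BR] asks for the sharp moment condition on $T_e$. Let $\vartheta_c(d)$ be the infimum of the exponents that guarantee the QIP for bounded conductances. The two theorems give
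$$\vartheta_c(1)=1,\qquad \tfrac65\le\vartheta_c(2)\le\tfrac32,\qquad 2-\tfrac2d\le\vartheta_c(d)\le2-\tfrac2{d+2}\quad(d\ge3).$$
Thus $2$ is the smallest exponent that works in all dimensions, and one moment of $T_e$ suffices if and only if $d=1$. We do not determine $\vartheta_c(d)$ exactly for $d\ge2$.

Neither exponent in (ii) can be lowered. For the negative moment, use the static example in §6.1. For the positive moment, take spatially constant $a_t\ge1$ with infinite mean, as in [B2]. See also [BBT].

### Method

We never prove that the corrector is sublinear everywhere. It is sublinear on a stationary set of good space-time points. The walk's excursions from any such set have square-integrable diameter, by Kac's formula and the forward–backward martingale decomposition of Lyons and Zheng [LZ]. Hence it suffices to construct a corrector with integrable gradient (§§2–4). The idea of observing the walk on a good set, or time-changing it, appears in [M, BPr, BM].

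To construct the corrector under (i), we follow [MO, BR] in comparing the gradient on an edge with its values at times when the edge is open. The new input is a bound on the oscillation in time of solutions of the heat equation (§5).

Throughout, $z$ denotes a neighbour of the origin and $\mu=\sum_za_0(0,z)$. We always assume
$$\mathbb E\mu<\infty,\qquad T_e<\infty\ \text{ a.s.}\tag{1}$$
Each of (i)–(iii) implies (1). In case (ii), this follows from $a_0(e)>0$ and Birkhoff's theorem for time shifts.

## 2. The stationary two-sided walk

Let $p^{s,t}(x,y)$ be the transition function of the minimal chain. Expand it as a sum over paths and jump times. By symmetry of $a$, it is also the probability that the chain run backward in time goes from $(t,y)$ to $(s,x)$. Hence $\sum_xp^{s,t}(x,y)\le1$, and
$$\mathbb E\sum_yp^{0,t}(0,y)\,\mu(\tau_{t,y}\omega)=\mathbb E\Big[\mu\sum_yp^{-t,0}(-y,0)\Big]\le\mathbb E\mu .$$
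The expected number of jumps by time $t$ is therefore at most $t\,\mathbb E\mu$. So the forward chain does not explode, and likewise the backward chain. Thus $p^{s,t}$ is a.s. doubly stochastic.

Extend $X$ to negative times by an independent backward chain. Let $\mathbf P$ be the joint law of $(\omega,X)$, and put
$$\omega_t=\tau_{t,X_t}\omega,\qquad\Theta_s(\omega,X)=(\omega_s,\,X_{s+\cdot}-X_s).$$

The flow $\Theta$ preserves $\mathbf P$. To see this, let $Q_\omega$ be the sum over $x$ of the two-sided laws with $X_0=x$. It gives mass $\prod_ip^{t_i,t_{i+1}}(x_i,x_{i+1})$ to the event $\{X_{t_i}=x_i\ \forall i\}$, so it is covariant under space-time shifts. For $\Phi\ge0$, decomposing according to the value of $X_s$ gives
$$\mathbf E[\Phi\circ\Theta_s]=\sum_y\mathbb E\,Q_\omega[\Phi;\,X_{-s}=-y,\ X_0=0]=\mathbf E\Phi .$$

As in [BR], for every $f\in L^1(\mathbb P)$,
$$\frac1t\int_0^tf(\omega_s)\,ds\to\mathbb Ef\qquad\mathbf P\text{-a.s.}\tag{2}$$
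Indeed, the forward and backward Birkhoff limits coincide and are independent given $\omega$. They therefore equal a function $g(\omega)$, and $g(\omega_t)=g(\omega)$ a.s. for each $t$. Since $p^{0,t}(0,0)>0$, the function $g$ is invariant under time shifts. Since $p^{0,t}(0,z)>0$ when $t\ge T_{\{0,z\}}$, it is also invariant under space shifts. So it is constant.

Let $F_t(x,y)=-F_t(y,x)$ be a stationary scalar or vector field on oriented edges, with
$$\|F\|^2:=\mathbb Eq_F<\infty,\qquad q_F:=\sum_za_0(0,z)|F_0(0,z)|^2 .$$
Gradients are written $\nabla u_t(x,y)=u(t,y)-u(t,x)$. Define
$$Y_t(F)=\sum_{\text{jump times }s\in(0,t]}F_s(X_{s-},X_s),\qquad I_t(F)=\int_0^t\sum_{y\sim X_s}a_s(X_s,y)F_s(X_s,y)\,ds .$$
Then $M_t(F)=Y_t(F)-I_t(F)$ is a square-integrable martingale, and $|M_t|^2$ has compensator $\int_0^tq_F(\omega_s)\,ds$.

Let $(\hat M_t)_{t\ge0}$ be the corresponding martingale of the backward chain. Reversing time changes the sign of the jump sum and leaves the integral unchanged. So for $0\le t\le s$, except at jump times $t$,
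$$(\hat M_s-\hat M_{s-t})\circ\Theta_s=-Y_t-I_t.\tag{3}$$
Taking $s=t$, and adding or subtracting $M_t=Y_t-I_t$, yields
$$\mathbf E|Y_t(F)|^2\le t\|F\|^2,\qquad \mathbf E|I_t(F)|^2\le t\|F\|^2.\tag{4}$$

**Lemma 3 (excursions).** *Let $G\subset\Omega$ be measurable and let $\sigma=\min\{n\in\mathbb N,\ n\ge1:\omega_n\in G\}$. Then*
$$\mathbf E\Big[1_G(\omega)\sup_{0\le t\le\sigma}|M_t(F)|^2\Big]\le4\|F\|^2,\qquad\mathbf E\Big[1_G(\omega)\sup_{0\le t\le\sigma}|Y_t(F)|^2\Big]\le9\|F\|^2 .$$

*Proof.* By Poincaré recurrence, $\sigma<\infty$ a.s. on $\{\omega\in G\}$. The induced map $\Theta_\sigma$ preserves the restriction of $\mathbf P$ to this event. The sets $\Theta_n\{\omega\in G,\sigma>n\}$, $n\ge0$, are disjoint, which gives Kac's bound
$$\mathbf E\Big[1_G\int_0^\sigma q_F(\omega_s)\,ds\Big]\le\mathbf E\int_0^1q_F(\omega_s)\,ds=\|F\|^2 .$$
Since $\sigma$ is a stopping time, Doob's inequality gives the first claim.

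The same bound holds for $\hat M$ stopped at $\hat\sigma=\min\{n\ge1:\omega_{-n}\in G\}$. On $\{\omega\in G\}$ we have $\hat\sigma\circ\Theta_\sigma=\sigma$. Hence (3) with $s=\sigma$ gives
$$2\sup_{t\le\sigma}|Y_t|\le\sup_{t\le\sigma}|M_t|+2\Big(\sup_{t\le\hat\sigma}|\hat M_t|\Big)\circ\Theta_\sigma .$$
Take $L^2$ norms on $\{\omega\in G\}$. ∎

## 3. An integrable harmonic coordinate suffices

A *harmonic coordinate* is a measurable map $\psi:\mathbb R\times\mathbb Z^d\times\Omega\to\mathbb R^d$ with the following properties. The first two are required on a shift-invariant set of full measure.

- **(H1)** $\psi(t+s,x+y,\omega)-\psi(s,y,\omega)=\psi(t,x,\tau_{s,y}\omega)$.
- **(H2)** $\psi$ is locally absolutely continuous in $t$, and $\partial_t\psi+L_t\psi=0$ for a.e. $t$.
- **(H3)** $\|\nabla\psi\|<\infty$, and $\psi(0,z)$ is integrable with mean $z$.

**Proposition 4.** *If a harmonic coordinate exists, the QIP holds with $\Sigma=\mathbb E\sum_za_0(0,z)\,\psi(0,z)\psi(0,z)^{\mathsf T}$.*

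*Proof.* Put $\chi(t,x)=\psi(t,x)-x$ and $\mathcal Q_r=\{(t,x):|t|\le r^2,\ |x|_\infty\le r\}$.

**Step 1: smooth averages of $\chi$ are sublinear.** In this step $r\to\infty$ along powers of $2$. For $f\in L^1(\mathbb P)$, almost surely,
$$r^{-d-2}\int\sum_x\phi(t/r^2,x/r)\,f(\tau_{t,x}\omega)\,dt\to\mathbb Ef\int\phi,\tag{5}$$
uniformly over any bounded equicontinuous family of functions $\phi$ with common compact support. When $\phi$ is the indicator of a box with a corner at the origin, the dilated boxes are nested and (5) is Tempelman's ergodic theorem [Kr, Chapter 6]. Inclusion–exclusion extends it to all rational boxes. Uniform approximation by step functions, using the same theorem for $|f|$, gives the stated form.

Fix $0\le\rho\in C_c^\infty((-1,1)^{1+d})$ with $\rho(0)>0$. Let $\rho_r(t,x)$ be $\rho(t/r^2,x/r)$ normalized to have mass one on $\mathbb R\times\mathbb Z^d$, and set
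$$\mathcal A_rg(s,y)=\int\sum_x\rho_r(t-s,x-y)\,g(t,x)\,dt .$$
The spatial gradient of $\chi$ is stationary, integrable and centred. By (5), the spatial gradient of $\mathcal A_r\chi$ is $o(1)$ uniformly on $\mathcal Q_{2r}$.

The fluxes $J_i(t,x)=a_t(x,x+e_i)\nabla\psi_t(x,x+e_i)$ are stationary, and integrable by Cauchy–Schwarz. By (H2) and summation by parts,
$$\partial_s\mathcal A_r\chi(s,y)=\sum_i\int\sum_x\big[\rho_r(t-s,x+e_i-y)-\rho_r(t-s,x-y)\big]J_i(t,x)\,dt .$$
Difference quotients of $\rho$ have integral zero. By (5), the right side is therefore $o(1/r)$ uniformly on $\mathcal Q_{2r}$. Consequently
$$\operatorname*{osc}_{\mathcal Q_{2r}}\mathcal A_r\chi=o(r)\quad\text{a.s.}\tag{6}$$

Let $c_r(\omega)=\mathcal A_r\chi(0,0)$. The averaging operators commute, so (6) gives
$$c_r+o(r)=\mathcal A_{2r}\mathcal A_r\chi(0,0)=\mathcal A_r\mathcal A_{2r}\chi(0,0)=c_{2r}+o(r).$$
Summing over dyadic scales shows that $c_r=o(r)$ a.s.

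**Step 2: a good set.** Fix $\delta\in(0,1)$. By Egorov's theorem, $c_r/r\to0$ uniformly on some set $G$ with $\mathbb P(G)>1-\delta$. By (H1),
$$\chi(s,y)=\mathcal A_r\chi(s,y)-c_r(\tau_{s,y}\omega).$$
Together with Step 1, this gives, for a.e. $\omega$,
$$\sup\{|\chi(s,y)|:(s,y)\in\mathcal Q_r,\ \tau_{s,y}\omega\in G\}=o(r).\tag{7}$$
By monotonicity, (7) holds for all real $r\to\infty$.

**Step 3: the corrector along the walk.** By (H2), $N_t:=\psi(t,X_t)$ equals $M_t(\nabla\psi)$. Also $X_t=Y_t(F)$ for $F(x,y)=y-x$, and $\|F\|^2=\mathbb E\mu$.

Condition on $\omega\in G$. Let $0=\sigma_0<\sigma_1<\cdots$ be the nonnegative integer times $n$ with $\omega_n\in G$, and put
$$D_k=\sup_{\sigma_k\le t\le\sigma_{k+1}}|\chi(t,X_t)-\chi(\sigma_k,X_{\sigma_k})|=D_0\circ\Theta_{\sigma_k}.$$
The $D_k$ are identically distributed. They are square integrable by Lemma 3, since $\chi(t,X_t)=N_t-X_t$. By Borel–Cantelli, $\max_{k\le n}D_k=o(\sqrt n)$ a.s.

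Let $r_n=\sqrt n+\sup_{0\le t\le n}|X_t|$. If $\sigma_k\le n$, then $k\le n$, and the point $(\sigma_k,X_{\sigma_k})$ is covered by (7) with $r=r_n$. Hence $\sup_{t\le n}|N_t-X_t|=o(r_n)$. It follows that $r_n\le\sqrt n+\sup_{t\le n}|N_t|+o(r_n)$, and so
$$\sup_{0\le t\le n}|N_t-X_t|=o\Big(\sqrt n+\sup_{0\le t\le n}|N_t|\Big).\tag{8}$$
This holds a.s. on $\{\omega\in G\}$. Since $\delta$ is arbitrary, it holds $\mathbf P$-a.s.

**Step 4: the martingale.** For a.e. $\omega$, $N$ is a square-integrable $P_\omega$-martingale. By (2), $\langle N\rangle_t/t\to\Sigma$. The Lindeberg condition follows by applying (2) to $\sum_za_0(0,z)|\psi(0,z)|^21_{\{|\psi(0,z)|>K\}}$ and letting $K\to\infty$.

These are the hypotheses of the martingale functional central limit theorem [JS, §VIII.3]. So $n^{-1/2}N_{n\cdot}$ converges to Brownian motion with covariance $\Sigma$. In particular $n^{-1/2}\sup_{t\le n}|N_t|$ is tight, and (8) transfers the convergence to $X$.

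Finally, suppose $v\cdot\Sigma v=0$. Then $a\,\nabla(v\cdot\psi)=0$ a.e., so $v\cdot\psi$ is constant in time by (H2). Since $T_e<\infty$, its gradient vanishes on every edge. Taking means gives $v=0$. ∎

## 4. Construction of the harmonic coordinate

Let $\varepsilon$ run through $1,\frac12,\frac13,\dots$ and put $a^\varepsilon=a\wedge\varepsilon^{-1}$. Let $L^\varepsilon_t$, $p_\varepsilon$ and $\|\cdot\|_\varepsilon$ be the objects associated with $a^\varepsilon$. Fix a coordinate $j$ and define
$$u_\varepsilon(t,x)=\varepsilon\int_t^\infty e^{-\varepsilon(s-t)}\sum_yp_\varepsilon^{t,s}(x,y)\,y_j\,ds,\qquad\varphi_\varepsilon(t,x)=u_\varepsilon(t,x)-x_j .$$
The rates are bounded, so $\varphi_\varepsilon$ is a bounded stationary field, Lipschitz in time. The backward Kolmogorov equation gives
$$\partial_tu_\varepsilon+L_t^\varepsilon u_\varepsilon=\varepsilon\varphi_\varepsilon.\tag{9}$$

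Multiply (9) by $\varphi_\varepsilon$, integrate over $t\in[0,1]$, and take expectations. The time derivative drops out by stationarity, leaving
$$2\varepsilon\,\mathbb E\varphi_\varepsilon^2+\|\nabla u_\varepsilon\|_\varepsilon^2=\langle\nabla u_\varepsilon,\nabla x_j\rangle_\varepsilon .$$
By Cauchy–Schwarz,
$$\|\nabla u_\varepsilon\|_\varepsilon^2\le\mathbb E\mu,\qquad\varepsilon\,\mathbb E\varphi_\varepsilon^2\le\mathbb E\mu.\tag{10}$$
Put $g_\varepsilon(z)=u_\varepsilon(0,z)-u_\varepsilon(0,0)$. This has mean $z_j$.

**Lemma 5.** *If $(g_\varepsilon(z))_\varepsilon$ is uniformly integrable for all $z$ and $j$, then a harmonic coordinate exists.*

*Proof.* By the Dunford–Pettis theorem, $g_\varepsilon(z)\to g(z)$ weakly in $L^1$ along a subsequence, and $\mathbb Eg(z)=z_j$.

Write $a=a_0(0,z)$. The sequence $\sqrt{a^\varepsilon}g_\varepsilon(z)$ is bounded in $L^2$. Testing against bounded functions supported on $\{a\le K\}$ shows that it converges weakly in $L^2$ to $\sqrt a\,g(z)$. Since $\sqrt{a^\varepsilon}\to\sqrt a$ in $L^2$, we get $a^\varepsilon g_\varepsilon(z)\to a\,g(z)$ weakly in $L^1$. By (10), the stationary time derivatives
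$$\varepsilon\varphi_\varepsilon(0,0)-\sum_za_0^\varepsilon(0,z)g_\varepsilon(z)$$
therefore converge weakly in $L^1$ to $-\sum_za_0(0,z)g(z)$.

By Mazur's lemma, there are convex combinations $\tilde u_n$ of the $u_\varepsilon$ whose gradients and time derivatives converge to these limits in $L^1(\mathbb P)$, with summable errors. For a.e. $\omega$, the gradients then converge on every edge at time $0$. By Fubini, the gradients and time derivatives also converge in $L^1_{\rm loc}(dt)$.

Hence, for every $x$, the function $\tilde u_n(\cdot,x)-\tilde u_n(0,0)$ converges in $W^{1,1}_{\rm loc}(\mathbb R)$, and the limit $\psi_j$ satisfies (H2). The set of $\omega$ for which this holds is shift-invariant. On it, (H1) passes to the limit. Finally, $\psi_j(0,z)=g(z)$ a.s., which gives (H3). ∎

**Proof of Theorem 1(ii).** For any event $E$, (10) and Cauchy–Schwarz give
$$\mathbb E[|g_\varepsilon(z)|;E]^2\le\mathbb E\mu\cdot\mathbb E[1+a_0(0,z)^{-1};E].$$
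This proves uniform integrability. Apply Lemma 5 and Proposition 4. ∎

## 5. Conductances that may vanish

In this section $a\le1$, so $a^\varepsilon=a$.

### 5.1 Oscillation in time

Integrating the heat equation directly gives the next estimate with $S^2$ in place of $S^\gamma$. The improvement needs no lower bound on $a$.

**Proposition 6.** *Let $u(t,x)-x_j$ and $f$ be stationary. Suppose $u$ is locally absolutely continuous in time and $\partial_tu+L_tu=f$. Then for $S\ge1$ and $A>0$,*
$$\mathbb P\Big(\operatorname*{osc}_{[0,S]}u(\cdot,0)>A\Big)\le\frac{C_d}{A^2}\Big(S^\gamma\|\nabla u\|^2+S^2\,\mathbb Ef^2\Big).$$

*Proof.* We merge sites whose values are nearly equal, so that the fluxes between them cancel. The merging map is the convex clustering map of statistics [HJBV]. Grouping sites by value is also familiar from averaging algorithms [NOOT].

Fix an integer $R\ge1$ and put
$$\eta_x=(1-|x|_\infty/R)_+,\qquad w_x=\eta_x^2,\qquad B=\{x:w_x>0\},\qquad W=\sum_xw_x,\qquad\lambda=\frac A{4W}.$$
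Then $c_d|B|\le W\le|B|\le(2R)^d$.

**Step 1: merging.** For $u\in\mathbb R^B$, let $v\in\mathbb R^B$ minimize
$$\frac12\sum_{x\in B}w_x(v_x-u_x)^2+\frac\lambda2\sum_{x,y\in B}w_xw_y|v_x-v_y| .$$
The map $u\mapsto v$ is the proximal map of a convex function, so it is Lipschitz. The optimality condition is
$$u_x-v_x=\lambda\sum_{y\in B}w_ys_{xy},\tag{11}$$
where $s_{xy}=-s_{yx}\in[-1,1]$, and $s_{xy}=1$ if $v_x>v_y$. In particular,
$$|u_x-v_x|\le A/4.\tag{12}$$

Suppose $v_x>v_y$. For every $x'\in B$, either $v_x>v_{x'}$ or $v_{x'}>v_y$. In both cases $s_{xx'}\ge s_{yx'}$. For $x'\in\{x,y\}$, the difference $s_{xx'}-s_{yx'}$ equals $1$. Subtracting (11) at $y$ from (11) at $x$ therefore shows
$$v_x\ne v_y\quad\Longrightarrow\quad|u_x-u_y|\ge\lambda(w_x+w_y).\tag{13}$$

**Step 2: the speed of the merged values.** Apply this map to $u_x(t)=u(t,x)$. Then $v(t)$ is absolutely continuous. For a.e. $t$, we have $\dot v_x=\dot v_y$ whenever $v_x=v_y$. Fix such a $t$ at which the equation for $u$ also holds, and let $\Lambda$ be a level set of $v(t)$. Write $w(\Lambda)=\sum_\Lambda w_x$, and let $\dot v_\Lambda$ be the common derivative.

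Multiply (11) by $w_x$ and sum over $x\in\Lambda$. The terms with $y\in\Lambda$ cancel, and the remaining signs are constant near time $t$. Hence
$$w(\Lambda)\dot v_\Lambda=\sum_{x\in\Lambda}w_x\dot u_x=\sum_{x\in\Lambda}w_xf_x-\sum_{x\in\Lambda}\sum_{y\sim x}w_x\,a_t(x,y)(u_y-u_x).$$

Put $q_x=\sum_{y\sim x}a_t(x,y)(u_y-u_x)^2$. In the double sum, write $w_x=(w_x\wedge w_y)+(w_x-w_y)_+$.

- The terms containing $w_x\wedge w_y$ cancel for $y\in\Lambda$ and vanish for $y\notin B$. For $y\in B\setminus\Lambda$, (13) gives $w_x\wedge w_y\le|u_y-u_x|/\lambda$.
- For the other terms, use $(w_x-w_y)_+\le2\eta_x/R$ and $\sum_ya_t(x,y)|u_y-u_x|\le\sqrt{2dq_x}$.

With $b_x=|f_x|+2R^{-1}\sqrt{2dq_x}$, we obtain for $x\in\Lambda$
$$|\dot v_x|\le\alpha_x+\beta_x,\qquad\alpha_x=\frac{\sum_{y\in\Lambda}\eta_yb_y}{w(\Lambda)},\qquad\beta_x=\frac{\sum_{y\in\Lambda}q_y}{\lambda\,w(\Lambda)} .$$
Sum over the level sets, using Cauchy–Schwarz for $\alpha$:
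$$\sum_Bw_x\alpha_x^2\le\sum_Bb_x^2,\qquad\sum_Bw_x\beta_x=\lambda^{-1}\sum_Bq_x.\tag{14}$$

**Step 3: counting.** If $\operatorname{osc}_{[0,S]}u_x>A$, then (12) implies $\int_0^S\alpha_x\,dt>A/4$ or $\int_0^S\beta_x\,dt>A/4$. By (14),
$$\sum_Bw_x1\Big\{\operatorname*{osc}_{[0,S]}u_x>A\Big\}\le\frac{16}{A^2}\int_0^S\sum_B\big(S\,b_x^2+Wq_x\big)\,dt .$$
Take expectations, use stationarity, and divide by $W$. The probability in question is at most
$$C_dA^{-2}\big[(S^2R^{-2}+SR^d)\|\nabla u\|^2+S^2\,\mathbb Ef^2\big].$$
Choose $R=\lceil S^{1/(d+2)}\rceil$. ∎

### 5.2 Proof of Theorem 1(i)

Let $e=\{0,z\}$. We claim that, uniformly in $\varepsilon$ and $S\ge1$,
$$\mathbb P(|g_\varepsilon(z)|>A,\ T_e\le S)\le CS^\gamma A^{-2}.\tag{15}$$
If $S>1/\varepsilon$, this follows from $\mathbb Eg_\varepsilon(z)^2\le C/\varepsilon$, which is a consequence of (10).

Now let $S\le1/\varepsilon$. Average the gradient against the probability measure $a_t(e)\,dt$ on $[0,T_e]$. On $\{T_e\le S\}$ this gives
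$$|g_\varepsilon(z)|\le\operatorname*{osc}_{[0,S]}u_\varepsilon(\cdot,0)+\operatorname*{osc}_{[0,S]}u_\varepsilon(\cdot,z)+\Big(\int_0^Sa_t(e)\,|u_\varepsilon(t,z)-u_\varepsilon(t,0)|^2dt\Big)^{1/2}.$$
The last term has second moment at most $CS$. Proposition 6 applies to the first two terms with $f=\varepsilon\varphi_\varepsilon$, for which $S^2\,\mathbb Ef^2\le CS^2\varepsilon\le CS$. This proves (15).

Therefore $\mathbb P(|g_\varepsilon(z)|>A)\le CS^\gamma A^{-2}+CS^{-\vartheta}$. For $A\ge1$, choose $S=A^{2/(\gamma+\vartheta)}$ to get
$$\sup_\varepsilon\mathbb P(|g_\varepsilon(z)|>A)\le CA^{-2\vartheta/(\gamma+\vartheta)}.$$
Since $\vartheta>\gamma$, we have $2\vartheta/(\gamma+\vartheta)>1$, so the family is uniformly integrable. Apply Lemma 5 and Proposition 4. ∎

### 5.3 Proof of Theorem 1(iii)

As in [B2, BPa], we use positivity of the gradient. Independent walks on $\mathbb Z$ cannot cross without meeting, so a coupling shows that $u_\varepsilon(t,\cdot)$ is nondecreasing.

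Write $b_t=a_t(0,1)$, $T=T_{\{0,1\}}$ and $g_t=u_\varepsilon(t,1)-u_\varepsilon(t,0)\ge0$. Take the difference of (9) at $1$ and $0$, and drop the nonpositive terms. This gives $\dot g_t\le(2b_t+\varepsilon)g_t$.

The time $T^-=\inf\{s\ge0:\int_{-s}^0b_t\,dt\ge1\}$ has the same law as $T$. By (10) and $\mathbb ET<\infty$,
$$\mathbb E[g_0;\,T^->1/\varepsilon]\le C\big(\varepsilon^{-1}\mathbb P(T>1/\varepsilon)\big)^{1/2}\to0.\tag{16}$$
On $\{T^-\le1/\varepsilon\}$, Gronwall's inequality gives $g_0\le e^3g_{-s}$ for $0\le s\le T^-$. Hence $g_0\le e^3\int_0^{T^-}b_{-s}g_{-s}\,ds$ on this event.

Note that $\{s<T^-\circ\tau_{s,0}\}=\{s<T\}$. For any event $E$ and any $K>0$, stationarity, Cauchy–Schwarz and (10) give
$$\begin{aligned}\mathbb E[g_0;\,E,\ T^-\le1/\varepsilon]&\le e^3\,\mathbb E\Big[b_0g_0\int_0^T1_E\circ\tau_{s,0}\,ds\Big]\\&\le C\big(K^2\,\mathbb P(E)+\mathbb E[b_0T^2;\,T>K]\big)^{1/2}.\end{aligned}\tag{17}$$
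Moreover $T\circ\tau_{s,0}\ge T-s$, so
$$\tfrac12\mathbb E[b_0T^2]\le\mathbb E\Big[b_0\int_0^TT\circ\tau_{s,0}\,ds\Big]=\mathbb E\Big[T\int_0^{T^-}b_{-s}\,ds\Big]=\mathbb ET<\infty .$$
Thus (16) and (17) give uniform integrability. Apply Lemma 5 and Proposition 4. ∎

## 6. Proof of Theorem 2

We build walls in which every edge opens periodically, but mostly at times when its endpoints have nearly the same "temperature". The designs imitate regenerative and countercurrent heat exchangers. Compare Komisarski's use of heat exchange for products of conditional expectations [Ko].

### 6.1 Stacking walls

A *wall* is a slab $\mathbb Z^{d-1}\times\{0,\dots,\Delta\}$ carrying conductances $a\in[0,1]$, a function $H$ that is Lipschitz in time, and a bounded antisymmetric edge field $K$. All three are periodic in time and in the first $d-1$ coordinates. We require:

- $H=0$ on the bottom layer and $H=1$ on the top layer;
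- $a=1$ and $K=0$ on edges within these two layers;
- $\partial_tH(t,x)=\sum_ya_t(x,y)K_t(x,y)$ at every site of the slab, for a.e. $t$.

The *energy* of the wall is the time average of $\sum_ea(|\nabla H|^2+K^2)$ per unit horizontal area. Its *$\vartheta$-cost* is $\sum_eT_e^\vartheta$ per unit area, averaged over the starting time. Since $T_e\ge1$, the cost is at least $\Delta$.

**Lemma 7.** *Let $p,q>0$. Suppose that for each integer $m\ge m_0$ there is a wall with $|H|\le C$, energy $O(m^{-q})$, and $\vartheta$-cost $O(m^{p\vartheta})$ for every $\vartheta$ sufficiently close to $q/p$. Then the conclusion of Theorem 2 holds with $q/p$ in place of $\vartheta_*(d)$.*

*Proof.* Let $\xi$ have law $P(\xi=m)\propto m^{-q-1}$, $m\ge m_0$. Stack independent walls of type $\xi$, identifying consecutive boundary layers. Shift each wall by an independent uniform element of its period cell in time and horizontal space.

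For $\vartheta<q/p$ the mean cost is finite, and hence so is $E\Delta$. Take the stationary version of this renewal structure in direction $e_d$. It is stationary under all space-time shifts. It is ergodic already under $\tau_{0,e_d}$, being a tower over a Bernoulli shift. Also $\mathbb ET_e^\vartheta<\infty$ for $\vartheta<q/p$.

Fix $n\ge m_0$, and put
$$Z_n=E[\xi^q;\,\xi\le n],\qquad c_m=m^q1_{\{m\le n\}}/Z_n .$$
On each wall of type $m$, let $U=c_mH+\text{const}$ and $\tilde K=c_mK$. Choose the constants so that the values of $U$ agree on shared layers. Then $\nabla U$ and $\tilde K$ are stationary, and
$$\|\nabla U\|^2+\|\tilde K\|^2\le CE[c_\xi^2\,\xi^{-q}]=C/Z_n .$$
We have $U(t,X_t)-U(0,0)=Y_t(\nabla U)+I_t(\tilde K)$. By (4), its second moment is at most $Ct/Z_n$.

Since $Ec_\xi=1$, the law of large numbers gives $U(t,x)/x_d\to1/E\Delta$ as $|x_d|\to\infty$, uniformly in the other variables. So
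$$|X_t\cdot e_d|\le2E\Delta\,|U(t,X_t)-U(0,0)|+C_n(\omega),$$
with $C_n(\omega)<\infty$ a.s. Therefore
$$\limsup_{t\to\infty}\mathbf P(|X_t\cdot e_d|>\delta\sqrt t)\le\frac{C}{\delta^2Z_n}.$$
The right side tends to $0$ as $n\to\infty$, because $E\xi^q=\infty$. ∎

The static wall with $\Delta=1$, vertical conductances $1/m$ and $K=0$ has $p=q=1$. This proves Theorem 2 for $d=1$. In every dimension, it also shows that the negative moment in Theorem 1(ii) cannot be lowered.

### 6.2 Walls from circuits

Let $A$ and $\ell$ be large integers. Constants $C$ below do not depend on them. Let $h(t,x)$ be a function on a slab that is horizontally periodic, $2A$-periodic and continuous in $t$, and linear between integer times. Suppose $|h|\le CA$ and $|\partial_th|\le C$, with $h=0$ on the bottom layer and $h=A$ on the top layer. Assume also the following.

**(W1)** On each interval between consecutive integer times, the sites with $\partial_th\ne0$ form a periodic family of disjoint *circuits*, at most $C/\ell$ per unit area. A circuit has at most $C\ell$ sites, and consists of two connected halves joined by a designated edge, its *bridge*. The function $h(t,\cdot)$ is constant on each half, the two values differ by at most $C$, and $\partial_th$ sums to zero over the circuit.

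**(W2)** Apart from at most $C$ edges per unit area, each edge has either $\nabla h=0$ at all times or $|\nabla h|\ge1$ at all times.

Put $\tilde h(t,x)=h(t/\ell^2,x)$ and define
$$a_t(e)=\begin{cases}1,&\text{if }|\nabla\tilde h_t(e)|\le1/\ell,\\ 1/\ell,&\text{otherwise, if $e$ is currently a bridge},\\ 0,&\text{in all other cases.}\end{cases}$$

In each circuit, join spanning trees of the two halves by the bridge. Since $\partial_t\tilde h$ sums to zero, this tree carries a flow $J$ with $\sum_yJ(x,y)=\partial_t\tilde h(t,x)$. It satisfies $|J|\le C\ell\cdot\ell^{-2}=C/\ell$.

The tree edges within the halves have $a=1$ and zero gradient. The bridge has $a(|\nabla\tilde h|^2+(J/a)^2)\le C/\ell$. So each tree contributes at most $C/\ell$ to $\sum_ea(|\nabla\tilde h|^2+(J/a)^2)$. By (W2), the remaining edges contribute at most $C\ell^{-2}$ per unit area.

Take $H=\tilde h/A$, with $K=J/(Aa)$ on the trees and $K=0$ elsewhere. This gives a wall with
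$$\text{energy}\le C(A\ell)^{-2}.\tag{18}$$

Suppose $\nabla h(e)$ vanishes at some time. Since $|\partial_t\tilde h|\le C\ell^{-2}$, the edge then has $a_t(e)=1$ for at least one unit of time in each period. For such edges, from any starting time,
$$T_e\le2A\ell^2.\tag{19}$$

### 6.3 Dimension two

Let $A=m^2$, $\ell=m^4$ and $\Delta=m^3+3$. The horizontal period is $\ell$. Cut the square $\mathsf S=\{1,\dots,m^3\}\times\{2,\dots,m^3+1\}$ into consecutive horizontal strips $\mathsf S_0,\dots,\mathsf S_{A-1}$ of height $m$. Each strip has $\ell$ sites.

Let $\mathsf B$ consist of the row $\{0,\dots,\ell-1\}\times\{1\}$ together with all sites at sup-norm distance $1$ from $\mathsf S$. It is connected, and $\kappa=|\mathsf B|/\ell$ is bounded. With $\theta(t)=\operatorname{dist}(t,2A\mathbb Z)$, set
$$h=\theta\ \text{ on }\mathsf B,\qquad h=n-\kappa\min\{(\theta-n)_+,1\}\ \text{ on }\mathsf S_n .$$
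Put $h=0$ on the bottom row and $h=A$ at all remaining sites of the period cell.

While $\theta\in(n,n+1)$, the only circuit in the cell is $\mathsf B\cup\mathsf S_n$, and (W1) holds. There are two kinds of edges whose gradient is not identically zero.

- There are $O(\ell)$ edges per cell leaving $\mathsf B$. On each of them the gradient vanishes at some time, so (19) applies.
- There are at most $m^5$ edges per cell between consecutive strips. On these, $1\le|\nabla h|\le1+\kappa$ at all times.

So (W2) holds. Give the edges of the second kind the constant conductance $m^{-9}$, keeping $K=0$ on them. This adds at most $CA^{-2}m^5m^{-9}/\ell=Cm^{-12}$ to the energy.

By (18), the total energy is $O(m^{-12})$. For $\vartheta\ge1$, the cost is
$$O(m^3+m^{10\vartheta}+m^{1+9\vartheta})=O(m^{10\vartheta}).$$
Lemma 7 applies with $q/p=12/10=6/5$.

### 6.4 Dimensions $d\ge3$

Here the circuits are routed through a butterfly network. Let $k=d-2\ge1$, $A=m^k$, $\ell=m$ and $\Delta=2k+3$. The horizontal period cell is $\{0,\dots,2m-1\}^{k+1}$. Denote its points by $\zeta=(\zeta_0,\dots,\zeta_k)$, and put $y_i=\lfloor\zeta_i/2\rfloor$.

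For $0\le j\le k$ and $\pi\in\{0,1\}$, define
$$b_j(y)=\sum_{i>j}y_im^{i-1},\qquad\phi_j^\pi(y)=\pi+2\sum_{i<j}y_im^i,$$
$$h_j^\pi(t,y)=b_j(y)+\operatorname{dist}\big(t+\phi_j^\pi(y)-b_j(y),\,2m^j\mathbb Z\big).$$
This triangle wave does not depend on $y_j$. Its range is $\mathcal I_j(y)=[b_j,b_j+m^j]$, and
$$\mathcal I_0(y)\subset\dots\subset\mathcal I_k(y)=[0,A].$$
Since $m^j$ divides $b_j$, the value $h_j^\pi$ is the unique point of $\mathcal I_j(y)$ congruent to $\pm(t+\phi_j^\pi)$ modulo $2m^j$.

Label the interior layers of the slab, in order,
$$(0,k),\dots,(0,0),(1,0),\dots,(1,k).$$
A site of layer $(\pi,j)$ is a *wire site* if $j<k$ and $\zeta_i$ is even for all $i\ne j$. Put $h=h_j^\pi$ at the wire sites of this layer, and $h=h_k^\pi$ at its other sites. Put $h=0$ on the bottom layer and $h=A$ on the top layer. Condition (W2) holds because $\Delta$ is bounded.

**Bodies.** A *body of type $(\pi,j)$* is the set of sites in one period cell that use the formula $h_j^\pi$ and have prescribed $(y_i)_{i\ne j}$. The function $h(t,\cdot)$ is constant on each body.

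For $j<k$, a body is a segment of $2m$ sites. For $j=k$, it has $O(m)$ sites, and this number is the same for all bodies of types $(0,k)$ and $(1,k)$. Such a body is connected. Indeed, from any of its sites we can raise the even coordinates $\zeta_i$ to odd ones, one at a time. We can then move vertically to layer $(\pi,k)$, where the body is a box.

Bodies whose types label adjacent layers, and whose prescriptions are satisfied by a common $y$, touch at $\zeta=2y$.

**Circuits.** Fix $t\notin\mathbb Z$, $n\in\{0,\dots,A-1\}$ and $\pi$. Let $\nu$ be the element of $\{n,-n-1\}$ with the parity of $\lfloor t\rfloor+\pi$. Then $h_j^\pi(t,y)\in(n,n+1)$ if and only if
$$b_j(y)=m^j\lfloor n/m^j\rfloor\qquad\text{and}\qquad\sum_{i<j}y_im^i\equiv\frac{\nu-\lfloor t\rfloor-\pi}2\pmod{m^j}.$$
The first condition prescribes $y_i$, $i>j$, as base-$m$ digits of $n$. The second prescribes $y_i$, $i<j$, as digits of a residue modulo $m^k$ that does not depend on $j$.

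Hence exactly one body of each type per cell has its value in $(n,n+1)$. The prescriptions for $j$ and $j+1$ are compatible, so for fixed $\pi$ these $k+1$ bodies form a connected set. Writing $\{t\}=t-\lfloor t\rfloor$, their common value is $n+\{t\}$ if $\nu=n$, and $n+1-\{t\}$ otherwise.

The sets for $\pi=0$ and $\pi=1$ thus have equal size and opposite velocities. They touch across the layers $(0,0)$ and $(1,0)$, so together they form a circuit. There are $m^k$ circuits per area $(2m)^{k+1}$, and they cover all interior sites. This proves (W1).

**Every edge opens.** The ranges of $h$ at any two adjacent sites are nested:

- An interior site that is not a wire site has range $[0,A]$.
- The boundary layers are not adjacent to wire sites.
- Adjacent wire sites in the same layer have the same value.
- Vertically adjacent wire sites have the same $y$, and the intervals $\mathcal I_j(y)$ are nested.

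By the intermediate value theorem, the gradient on every edge vanishes at some time.

So (19) gives $T_e\le2m^d$ for all edges, and (18) gives energy $O(m^{-2(d-1)})$. Lemma 7 applies with $q/p=2-\frac2d$. This completes the proof of Theorem 2. ∎
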